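# Hyperbolic free-by-surface groups, and Gromov's Baumslag–Solitar question in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every hyperbolic right-angled Coxeter group $W$ with bipartite defining graph acts on a non-abelian free group $F$ of finite rank so that $F\rtimes W$ is hyperbolic. In particular, there are hyperbolic extensions of free groups by closed surface groups. We also obtain a hyperbolic group $(F_N\rtimes F_k)\rtimes\mathbb Z$ whose subgroup $F_N\rtimes F_k$ is not hyperbolic. Thus a group with a finite two-dimensional classifying space and no Baumslag–Solitar subgroups need not be hyperbolic.

## 1. Introduction

### Previous results

An outer automorphism of $F_N$ is *atoroidal* if no nonzero power fixes a nontrivial conjugacy class. By Bestvina–Feighn [BF92] and Brinkmann [Bri], $F_N\rtimes_\varphi\mathbb Z$ is hyperbolic exactly when $\varphi$ is atoroidal. Two basic questions arise when $\mathbb Z$ is replaced by a larger group.

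**Which groups occur as quotients in hyperbolic extensions?** Suppose $1\to H\to E\to\Gamma\to1$ is exact, with $H$ and $E$ non-elementary hyperbolic. Mosher proved that $\Gamma$ is hyperbolic [Mo96], and gave examples with $H$ a surface group and $\Gamma$ free [Mo97]. Bestvina–Feighn–Handel [BFH] gave examples with both $H$ and $\Gamma$ free.

North–south dynamics on geodesic currents, due to Martin and Uyanik (see [U14, U19]), produces many such examples by ping-pong [KaL, U19]. Dowdall and Taylor [DT] proved a general sufficient condition for hyperbolicity and constructed examples with torsion. To my knowledge, $\Gamma$ is virtually free in every previously known example. Kent and Leininger [KeL24] constructed atoroidal surface bundles over surfaces, but their fundamental groups are not known to be hyperbolic.

**Is the absence of Baumslag–Solitar subgroups enough?** A question attributed to Gromov [Be, Q 1.1] asks whether a group with a finite classifying space and no Baumslag–Solitar subgroups must be hyperbolic. Brady [Bra] found a finitely presented non-hyperbolic subgroup of a hyperbolic group, but it has no finite classifying space. Italiano, Martelli and Migliorini [IMM] answered the question negatively with a four-dimensional subgroup of a five-dimensional hyperbolic group.

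Dimensions two and three remained open; see [GKL, Question 1.1]. The answer is positive for free-by-cyclic groups [Bri] and for ascending HNN extensions of free groups [Mu].

### New results

For a finite simplicial graph $L$ with vertex set $S$, let
$$W_L=\langle S\mid s^2=1\ (s\in S),\ \ ss'=s's\ (s,s'\text{ adjacent})\rangle .$$
If $L$ has no 4-cycles, then $W_L$ is hyperbolic by Moussong's theorem [Da].

**Theorem A.** *Let $L$ be a finite bipartite graph without 4-cycles. There are a non-abelian free group $F$ of finite rank and a homomorphism $\rho\colon W_L\to\operatorname{Aut}(F)$ such that $F\rtimes_\rho\Gamma$ is hyperbolic for every quasiconvex subgroup $\Gamma\le W_L$, including $W_L$ itself.*

**Theorem B.** *There is $N\ge2$ such that, for every closed orientable surface $\Sigma$ of genus at least two, some semidirect product $F_N\rtimes\pi_1(\Sigma)$ is hyperbolic. In particular, $\operatorname{Out}(F_N)$ contains closed surface groups all of whose nontrivial elements are atoroidal.*

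**Theorem C.** *There are $N,k\ge2$ and a hyperbolic group $E=(F_N\rtimes F_k)\rtimes\mathbb Z$ whose subgroup $G=F_N\rtimes F_k$ is not hyperbolic. Consequently:*

1. *$G$ has a finite two-dimensional classifying space, contains no Baumslag–Solitar group, and is not hyperbolic.*
2. *$G$ embeds in a hyperbolic group with a finite three-dimensional classifying space.*
3. *$\operatorname{Out}(F_N)$ has a finitely generated free subgroup whose nontrivial elements are all atoroidal, but whose associated extension of $F_N$ is not hyperbolic.*

Both dimensions are optimal. Groups of dimension one are free, and finitely presented subgroups of two-dimensional hyperbolic groups are hyperbolic [Ge].

The rank of $F$ is very large, and the automorphisms we construct are reducible. We do not claim that $G$ is CAT(0), and we do not construct hyperbolic surface-by-surface groups.

### The idea

We use a finite family of graphs with the same vertices and edges, but different attaching maps. The two parts of $L$ give two colours. Each edge has one end of each colour. A Coxeter generator slides ends of its own colour along a spanning tree. Adjacent generators slide opposite ends and preserve each other's trees, so they commute.

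Along a long geodesic word, the trees used have pairwise disjoint edge sets. Hence, when a loop is transported along the word, no letter of the loop is first created and later cancelled. On the other hand, ends that meet at a vertex quickly separate, so a definite proportion of letters is created or cancelled every four steps. These two facts give flaring by a direct count.

Sections 2–4 carry this out and are elementary. Section 5 applies the Mj–Sardar combination theorem. Section 6 proves Theorem C.

## 2. A finite labelling of the walls

Fix $L$ as in Theorem A, with bipartition $S=S_1\sqcup S_2$, and put $W=W_L$. We may assume both parts are nonempty. Indeed, adding isolated vertices embeds $W$ as a retract, hence as a quasiconvex subgroup, of the new group.

Write $\operatorname{lk}(s)$ for the set of neighbours of $s$. A word in $S$ is *geodesic* if no shorter word represents the same element of $W$. Fix
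$$R=640,\qquad m=2R .$$

For a finite set $A$, let $U(A)=\langle A\mid a^2=1\ (a\in A)\rangle$. A word in $A$ is *reduced* if consecutive letters differ. The following use of retractions is standard.

**Lemma 2.1.** *There is a finite quotient $Q(A)$ of $U(A)$ with these properties.*

1. *Distinct reduced words of length at most $m$ have distinct images.*
2. *If $B\subseteq A$ and a word of length at most $m$ represents an element of $\langle B\rangle$ in $Q(A)$, then it does so in $U(A)$.*
3. *In $Q(A)$ we have $\langle B\rangle\cap\langle C\rangle=\langle B\cap C\rangle$ for all $B,C\subseteq A$.*

*Proof.* Since $U(A)$ is residually finite, there is a homomorphism $\pi$ to a finite group that is injective on the ball of radius $m$. Let $r_B$ be the retraction of $U(A)$ that kills $A\setminus B$. Define
$$Q(A)=U(A)\Big/\bigcap_{B\subseteq A}\ker(\pi r_B).$$
Taking $B=A$ gives (1). Since $r_Br_C=r_{B\cap C}$, every $r_B$ descends to $Q(A)$.

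If $g\in\langle B\rangle$ in $Q(A)$, then $g=r_B(g)$ there. For a word of length at most $m$, this equality lifts to $U(A)$ by (1). This proves (2). If $g\in\langle B\rangle\cap\langle C\rangle$, then $g=r_Br_C(g)=r_{B\cap C}(g)$, which proves (3). ∎

If $W$ acts on the right on a set $\Omega$, a *trajectory* of a word $s_1\cdots s_k$ is a sequence $x_0,\dots,x_k\in\Omega$ with $x_i=x_{i-1}s_i$.

**Proposition 2.2.** *There exist*

- *a finite nonempty right $W$-set $\Omega$;*
- *a finite set of "types" $T=T_1\sqcup T_2$ and a map $\tau\colon\Omega\times S\to T$ with $\tau(\Omega\times S_j)\subseteq T_j$;*
- *functions $\alpha_t,\beta_t$ on $\Omega$, for $t\in T$, where $\beta_t$, but not $\alpha_t$, may take a special value $\infty$,*

*with the following properties. Values other than $\infty$ are called finite.*

**(L1)** *$\tau(xs',s)=\tau(x,s)$ whenever $s'=s$ or $s'\in\operatorname{lk}(s)$.*

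**(L2)** *Let $t\in T_j$. If $s\in S_j$, then $\alpha_t(xs)\ne\alpha_t(x)$ and $\beta_t(xs)=\beta_t(x)$. If $s\notin S_j$, then $\alpha_t(xs)=\alpha_t(x)$.*

**(L3)** *If $t=\tau(x,s)$, then $\beta_t(x)=\infty$.*

**(L4)** *Along a trajectory of a geodesic word of length at most $m$, the types $\tau(x_{i-1},s_i)$ are pairwise distinct.*

**(L5)** *Let $x_0,\dots,x_4$ be a trajectory of a geodesic word whose four letters lie in $S_{3-j}$. For every $t\in T_j$, with at most one exception, $\beta_t$ takes two distinct finite values on this trajectory. If $t$ is an exception, then $\beta_t(x_i)=\infty$ for some $i$.*

*Proof.* The conditions concern $T_1$ and $T_2$ separately. It therefore suffices to construct, for each $j$, a finite $W$-set $\Omega_j$ carrying the data for $T_j$. We then pull everything back to $\Omega=\Omega_1\times\Omega_2$ with the diagonal action.

Fix $j$. Put $Q=Q(S_j)$ and $S'=S_{3-j}$. Using left cosets in $Q$, define the finite set
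$$A=\{(s',\,q\langle\operatorname{lk}(s')\rangle): s'\in S',\ q\in Q\}.$$
On $\Omega_j=Q\times Q(A)$, set
$$(q,h)s=(qs,h)\quad(s\in S_j),$$
$$(q,h)s'=\bigl(q,\ h\cdot(s',q\langle\operatorname{lk}(s')\rangle)\bigr)\quad(s'\in S').$$
These maps are involutions. They commute when $s\in\operatorname{lk}(s')$, so they define a right action of $W$.

For each pair $\xi=(s,q\langle s\rangle)$ with $s\in S_j$ and $q\in Q$, put
$$A_\xi=\{(s',q\langle\operatorname{lk}(s')\rangle):s'\in\operatorname{lk}(s)\}\subseteq A.$$
This is unchanged when $q$ is replaced by $qs$. Let $T_j$ be the set of pairs $t=(\xi,c)$, where $c$ is a left coset of $\langle A_\xi\rangle$ in $Q(A)$. Define
$$\tau((q,h),s)=(\xi,h\langle A_\xi\rangle),\qquad\text{where }\xi=(s,q\langle s\rangle).$$
For $t=(\xi,c)$, define
$$\alpha_t(q,h)=q,\qquad
\beta_t(q,h)=\begin{cases}\infty&h\in c,\\ h&h\notin c.\end{cases}$$
Properties (L1)–(L3) follow directly from these formulas.

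*Proof of (L4).* Suppose a type in $T_j$ is repeated. Then the geodesic word has a subword $sus$, with $s\in S_j$, whose two displayed letters $s$ have the same type. Let $(q,h)$ be the state just after the first $s$. By (L1), this type is $(\xi,h\langle A_\xi\rangle)$, where $\xi=(s,q\langle s\rangle)$.

Write $u=u_0s'_1u_1\cdots s'_ru_r$, where $s'_i\in S'$ and each $u_i$ is a possibly empty word in $S_j$. Put
$$v_i=u_0\cdots u_{i-1},\qquad a_i=(s'_i,\,qv_i\langle\operatorname{lk}(s'_i)\rangle).$$
The state after reading $u$ is $(qv_{r+1},\,ha_1\cdots a_r)$.

The word $a_1\cdots a_r$ is reduced. Indeed, if $a_i=a_{i+1}$, then $s'_i=s'_{i+1}$ and $u_i\in\langle\operatorname{lk}(s'_i)\rangle$ in $Q$. By Lemma 2.1(2), $u_i$ then commutes with $s'_i$ in $W$. So $s'_iu_is'_{i+1}$ could be shortened, a contradiction.

Equality of the two types says that $v_{r+1}\in\langle s\rangle$ in $Q$ and $a_1\cdots a_r\in\langle A_\xi\rangle$ in $Q(A)$. By Lemma 2.1(2) and reducedness, every $a_i$ lies in $A_\xi$. Thus $s'_i\in\operatorname{lk}(s)$, and $v_i\in\langle\operatorname{lk}(s'_i)\rangle$ in $Q$.

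By Lemma 2.1(2) again, in $W$ each $v_i$ with $i\le r$ commutes with $s'_i$, and $v_{r+1}\in\langle s\rangle$. Therefore
$$u=(v_1s'_1v_1^{-1})\cdots(v_rs'_rv_r^{-1})\,v_{r+1}=s'_1\cdots s'_r\,v_{r+1}$$
commutes with $s$. Hence $sus=u$, contradicting geodesicity.

*Proof of (L5).* We first show that
$$|A_\xi\cap A_{\bar\xi}|\le1\quad\text{whenever }\xi\neq\bar\xi. \tag{2.1}$$
Write $\xi=(s,q\langle s\rangle)$ and $\bar\xi=(\bar s,\bar q\langle\bar s\rangle)$. Two common elements would have distinct first coordinates $s'_1,s'_2$, each adjacent to both $s$ and $\bar s$. As $L$ has no 4-cycle, we get $s=\bar s$ and $\operatorname{lk}(s'_1)\cap\operatorname{lk}(s'_2)=\{s\}$. By Lemma 2.1(3),
$$q^{-1}\bar q\in\langle\operatorname{lk}(s'_1)\rangle\cap\langle\operatorname{lk}(s'_2)\rangle=\langle s\rangle .$$
So $\xi=\bar\xi$, which proves (2.1).

It follows that distinct types $(\xi,c)$ and $(\bar\xi,\bar c)$ satisfy $|c\cap\bar c|\le2$. If $\xi=\bar\xi$, the cosets are disjoint. Otherwise, by Lemma 2.1(3), their intersection is empty or a coset of $\langle A_\xi\cap A_{\bar\xi}\rangle$, which has order at most two.

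Now let $x_i=(q,h_i)$ be a trajectory as in (L5). Consecutive letters of a geodesic word differ, so $h_0,\dots,h_4$ are distinct by Lemma 2.1(1). If $t=(\xi,c)$ is an exception, at least four of these five elements lie in $c$. In particular, $\beta_t$ takes the value $\infty$. Two exceptions would give cosets with at least three common elements, which is impossible. ∎

## 3. The action on a free group

### The graphs

Regard the $\alpha_t$ and $\beta_t$ as an indexed family of $2|T|$ functions. Rename their finite values by powers of two, using a different power for each pair consisting of a member of the family and one of its finite values. This preserves (L1)–(L5).

Choose an integer $n$ greater than twice the largest power used, and view the finite values in $\mathbb Z/n$. If $f,f'$ are different members of the family, both finite at $x$ and $y$, then
$$f(x)\ne f(y)\quad\Longrightarrow\quad f(x)-f(y)\ne f'(x)-f'(y)\quad\text{in }\mathbb Z/n. \tag{3.1}$$
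Otherwise $f(x)+f'(y)=f(y)+f'(x)$ would hold in the integers, contradicting uniqueness of binary expansions.

For $x\in\Omega$, let $Y_x$ be the graph with vertex set $\mathbb Z/n\sqcup\{\infty\}$ and edges $e_{t,i}$, for $t\in T$ and $i\in\mathbb Z/n$. The edge $e_{t,i}$ has *type* $t$. Its two ends are attached as follows:
$$\text{head at } i+\alpha_t(x),\qquad \text{tail at } i+\beta_t(x),$$
where $i+\infty=\infty$.

An *end* will always mean the head or tail of a specified edge. The set of ends does not depend on $x$, although their positions do. For $t\in T_j$, give the head of $e_{t,i}$ colour $j$ and its tail colour $3-j$. By (L2), passing from $x$ to $xs$ with $s\in S_j$ moves only ends of colour $j$.

If $\beta_t(x)=\infty$, the edges of type $t$ form a spanning star in $Y_x$, centred at $\infty$. In this case write $[v,v']^t$ for the reduced path from $v$ to $v'$ in that star. By (L3), every $Y_x$ is connected. Hence
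$$F_x=\pi_1(Y_x,\infty)$$
is free of rank $n(|T|-1)\ge2$.

### The maps

Let $\Pi_x$ be the groupoid of edge paths in $Y_x$, up to homotopy relative to endpoints.

Suppose the edges of type $t$ form a spanning star in $Y_x$, and fix vertices $v,v'$. Erasing the letters of type $t$ is a bijection from the reduced paths from $v$ to $v'$ onto the freely reduced words in the remaining edges and their inverses. This is the usual bijection obtained by collapsing a spanning tree.

Let $x\in\Omega$, $s\in S$ and $t=\tau(x,s)$. By (L1) and (L3), the edges of type $t$ form a spanning star in both $Y_x$ and $Y_{xs}$. Define
$$\theta_{x,s}\colon\Pi_x\to\Pi_{xs}$$
by the following rule.

> **(∗)** A reduced path is sent to the unique reduced path that has the same endpoints and gives the same word when the letters of type $t$ are erased.

This is a groupoid isomorphism fixing all vertices. By (L1), $\theta_{xs,s}=\theta_{x,s}^{-1}$.

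**Lemma 3.1.** *If $s\in S_1$ and $s'\in S_2$ are adjacent, then*
$$\theta_{xs,s'}\,\theta_{x,s}=\theta_{xs',s}\,\theta_{x,s'} .$$

*Proof.* Put $t=\tau(x,s)$ and $t'=\tau(x,s')$. By (L1), $\tau(z,s)=t$ and $\tau(z,s')=t'$ for each $z\in\{x,xs,xs',xss'\}$. So both types form spanning stars in all four graphs.

By definition, $\theta_{z,s}$ sends each $[v,v']^t$ to $[v,v']^t$. Moreover, an edge of type $t'$ has the same endpoints in $Y_z$ and $Y_{zs}$: its head has colour 2, and its tail is at $\infty$ in both graphs. Thus $\theta_{z,s}$ fixes every such edge, and sends $[v,v']^{t'}$ to $[v,v']^{t'}$. Symmetrically, $\theta_{z,s'}$ preserves both kinds of star path.

Orient an arbitrary edge $e$ from its end of colour 1 to its end of colour 2. Suppose it runs from $v_1$ to $v_2$ in $Y_x$, and from $v'_1$ to $v'_2$ in $Y_{xss'}$. Then it runs from $v'_1$ to $v_2$ in $Y_{xs}$, and from $v_1$ to $v'_2$ in $Y_{xs'}$.

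By (∗), both $\theta_{x,s}$ and $\theta_{xs',s}$ send $e$ to the class of $[v_1,v'_1]^t\,e$. Both $\theta_{x,s'}$ and $\theta_{xs,s'}$ send $e$ to the class of $e\,[v'_2,v_2]^{t'}$. These formulas also hold when $e$ has type $t$ or $t'$. Both compositions therefore send $e$ to the class of
$$[v_1,v'_1]^t\;e\;[v'_2,v_2]^{t'} .$$
Since the edges generate $\Pi_x$, the compositions agree. ∎

Put
$$F=\mathop{\ast}_{x\in\Omega}F_x .$$
For $s\in S$, let $\rho(s)$ be the automorphism of $F$ that maps each $F_x$ to $F_{xs}$ by $\theta_{x,s}$. These automorphisms are involutions, and they satisfy the commutation relations by Lemma 3.1. They define a homomorphism
$$\rho\colon W\to\operatorname{Aut}(F).$$

## 4. The flaring inequality

Write $|w|$ for the number of edges in a reduced path $w$.

**Proposition 4.1.** *Let $s_1\cdots s_{2R}$ be a geodesic word with trajectory $x_0,\dots,x_{2R}$. Let $w_0$ be a reduced loop at $\infty$ in $Y_{x_0}$, and let $w_i=\theta_{x_{i-1},s_i}(w_{i-1})$ be its successive reduced images. Then*
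$$|w_0|+|w_{2R}|\ \ge\ 4\,|w_R| .$$

*Proof.* We may assume $w_0$ is nontrivial, so that every $w_i$ is nontrivial. Put $t_i=\tau(x_{i-1},s_i)$. By (L4), these types are distinct.

**Step 1: strands.** By (∗), erasing the letters of type $t_i$ from $w_{i-1}$ and from $w_i$ gives the same word. This matches the remaining letter occurrences of $w_{i-1}$ with those of $w_i$, preserving order. Call a maximal chain of matched occurrences a *strand*.

A strand carries a fixed oriented edge and is *alive* on an interval of times. Two strands keep their relative order while both are alive.

Since the $t_i$ are distinct, a strand of type $t_i$ is alive exactly on $[0,i-1]$ or exactly on $[i,2R]$. Every other strand is alive on $[0,2R]$. In particular,
$$\#\{\text{strands}\}\le|w_0|+|w_{2R}|. \tag{4.1}$$

Divide $[0,2R]$ into *blocks* $I=[4b,4b+4]$. Say that a strand *belongs to* $I$ if its type is one of $t_{4b+1},\dots,t_{4b+4}$, and let $c(I)$ be the number of such strands. A strand belongs to at most one block. If a strand is alive at some time in $I$ and does not belong to $I$, then it is alive throughout $I$.

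In Steps 2–4 we show that every block $I$ contains a time $p$ with
$$c(I)\ge |w_p|/20. \tag{4.2}$$

**Step 2: ends separate.** Call an end *restless* if it occupies two distinct vertices of $\mathbb Z/n$ during $I$.

A restless end cannot have the same position as another end throughout $I$. To see this, write the two positions as $i+f(x)$ and $i'+f'(x)$, with the first end restless. If $f$ and $f'$ are the same member of our family, then $i\ne i'$, and the positions differ whenever $f$ is finite. If they are different members, then agreement at the two times witnessing restlessness contradicts (3.1).

If the four letters of the block include both colours, every head is restless by (L2). Otherwise they all lie in some $S_{3-j}$. Then edges with types in $T_{3-j}$ have restless heads. By (L5), edges with types in $T_j$ have restless tails, with at most one exceptional type.

In all cases, every edge has a restless end, except possibly the edges of one type $t^*$. If $t^*$ exists, use (L5) to choose $p\in I$ with $\beta_{t^*}(x_p)=\infty$. Otherwise choose any $p\in I$.

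Let $k$ be the number of letters of $w_p$ that are not of the exceptional type. The exceptional edges, if any, form a star in $Y_{x_p}$. Since $w_p$ is a nontrivial reduced loop, we have $k\ge1$, and $w_p$ has at most two consecutive exceptional letters. Therefore
$$|w_p|\le k+2(k+1)\le5k. \tag{4.3}$$

**Step 3: many junctions break.** Add a marker at the beginning and at the end of each $w_i$. Treat the markers as always alive, each with a dummy end fixed at $\infty$. They are not counted as strands.

A *junction* of $w_p$ is a pair of consecutive letters or markers. Two ends meet at each junction, and they are distinct because $w_p$ is reduced. Call the junction *unstable* if these two ends have different positions at some time in $I$.

By Step 2, a junction containing a restless end is unstable. This includes junctions with a marker, because a restless end does not stay at $\infty$. Each of the $k$ non-exceptional letters is thus adjacent to an unstable junction. A junction is adjacent to at most two letters, so (4.3) gives
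$$\#\{\text{unstable junctions}\}\ge k/2\ge|w_p|/10. \tag{4.4}$$

**Step 4: charging junctions to strands.** We charge each unstable junction to a strand belonging to $I$.

If one of its adjacent strands belongs to $I$, charge that strand. It is alive at time $p$ and receives at most two charges of this kind.

Otherwise both neighbours are alive throughout $I$. At some time $r\in I$, the two ends that met at the junction are at different vertices. As $w_r$ is a loop at $\infty$, some strand lies between the two neighbours at time $r$. Order is preserved, so this strand is not alive at time $p$. It therefore belongs to $I$, and we charge it.

A strand receives at most one charge of the second kind. Indeed, its order relative to the strands and markers alive throughout $I$ is constant, so it lies in at most one of the relevant gaps. No strand receives charges of both kinds.

Thus there are at most $2c(I)$ unstable junctions. Together with (4.4), this proves (4.2).

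**Step 5: summation.** Each strand alive at time $R$ is alive throughout $[0,R]$ or throughout $[R,2R]$. So on one of these two halves, $|w_p|\ge|w_R|/2$ at every time $p$. That half consists of $R/4=160$ blocks. By (4.1) and (4.2),
$$|w_0|+|w_{2R}|\ \ge\ \sum_I c(I)\ \ge\ 160\cdot\frac{|w_R|}{40}=4|w_R| . \qquad∎$$

Identify $F$ with the fundamental group of the wedge of the graphs $Y_x$ at their vertices $\infty$. Let $\ell(w)$ be the length of the reduced based loop representing $w\in F$. This length is comparable, up to a multiplicative constant, to word length in any basis of $F$. For $g\in W$, put
$$\ell_g(w)=\ell(\rho(g)^{-1}w).$$

**Corollary 4.2.** *There is $C>0$ with the following property. If $(g_i)_{-a\le i\le b}$ is a geodesic in the Cayley graph of $(W,S)$, with $a,b\ge0$, then for all $w\in F$,*
$$\max\{\ell_{g_{-a}}(w),\ell_{g_b}(w)\}\ \ge\ C^{-1}\,2^{\min(a,b)/R}\,\ell_{g_0}(w).$$

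*Proof.* Each $\rho(s)$ changes $\ell$ by a bounded factor. This handles the case $\min(a,b)<R$, so assume $a,b\ge R$.

The length $\ell$ is additive over the syllables of the free product $F$. Each $\rho(s)$ permutes the factors, so it sends syllables to syllables. Also, if $g_i=g_{i-1}s_i$, then $\rho(g_i)^{-1}=\rho(s_i)\rho(g_{i-1})^{-1}$. Applying Proposition 4.1 to each syllable shows that $u_k=\ell_{g_{kR}}(w)$ satisfies
$$u_{k-1}+u_{k+1}\ge4u_k$$
whenever these terms are defined.

After possibly reversing the geodesic, we have $u_1\ge2u_0$. By induction, $u_{k+1}\ge2u_k$ for $k\ge0$. The final segment, of length less than $R$, costs only a bounded factor. ∎

## 5. Proofs of Theorems A and B

Let $1\to F\to E\to\Gamma\to1$ be an exact sequence of finitely generated groups. Choose a finite generating set of $E$ containing one for $F$, and use its image to generate $\Gamma$. Let $d_\gamma$ be the path metric in the fibre over $\gamma$ of the resulting map of Cayley graphs. A *$k$-qi lift* of a geodesic $(\gamma_i)$ in $\Gamma$ is a $(k,k)$-quasigeodesic $(y_i)$ in $E$ with $y_i$ over $\gamma_i$.

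**Combination theorem** (Mj–Sardar [MS]). *Suppose $\Gamma$ is hyperbolic and $F$ is non-elementary hyperbolic. Suppose that for each $k\ge1$ there are $\lambda>1$ and $r,M\in\mathbb N$ with the following property. Any two $k$-qi lifts $(y_i),(z_i)$ of a geodesic $(\gamma_i)_{|i|\le r}$ with $d_{\gamma_0}(y_0,z_0)\ge M$ satisfy*
$$\max_{i=\pm r}d_{\gamma_i}(y_i,z_i)\ge\lambda\,d_{\gamma_0}(y_0,z_0).$$
*Then $E$ is hyperbolic.*

*Proof of Theorem A.* Let $\Gamma\le W$ be quasiconvex. Then $\Gamma$ is hyperbolic, and its geodesics, for a fixed finite generating set, are uniform quasigeodesics in $W$. Fix a basis of $F$, with word length $\|\cdot\|$.

Let $(\gamma_i)_{|i|\le r}$ be a geodesic in $\Gamma$. By stability of quasigeodesics, a geodesic of $W$ from $\gamma_{-r}$ to $\gamma_r$ has a vertex $g_0$ uniformly close to $\gamma_0$. Thus $\ell_{g_0}$ and $\ell_{\gamma_0}$ are uniformly comparable. The distances from $g_0$ to $\gamma_{\pm r}$ tend uniformly to infinity with $r$. By Corollary 4.2, we can fix $r$ so that
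$$\max_{i=\pm r}\|\rho(\gamma_i)^{-1}w\|\ge3\,\|\rho(\gamma_0)^{-1}w\| \tag{5.1}$$
for every such geodesic and every $w\in F$.

Generate $E=F\rtimes_\rho\Gamma$ by the chosen generators of $F$ and $\Gamma$. For $u,v\in F$,
$$d_\gamma(u\gamma,v\gamma)=\|\rho(\gamma)^{-1}(u^{-1}v)\|.$$

Let $(y_i)$ and $(z_i)$ be $k$-qi lifts of $(\gamma_i)_{|i|\le r}$. Write $y_0=u\gamma_0$ and $z_0=v\gamma_0$. The points $y_i$ and $u\gamma_i$ lie in the same fibre and are at distance at most $(k+1)r+k$ in $E$. Balls in $E$ are finite, so their fibre distance is at most a constant $D_k$, independent of the geodesic and the lift. The same holds for $z_i$ and $v\gamma_i$.

Applying (5.1) to $w=u^{-1}v$ gives
$$\max_{i=\pm r}d_{\gamma_i}(y_i,z_i)\ge3\,d_{\gamma_0}(y_0,z_0)-2D_k .$$
The combination theorem applies with $\lambda=2$ and $M\ge2D_k$. ∎

**Remark 5.1.** Every infinite-order element $g\in W$ is atoroidal under $\rho$. Otherwise some $ug^a$, with $u\in F$ and $a\ne0$, would commute with a nontrivial element of $F$. This would give a copy of $\mathbb Z^2$ in the hyperbolic group $F\rtimes W$. In particular, every torsion-free subgroup of $W$ embeds in $\operatorname{Out}(F)$.

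*Proof of Theorem B.* Let $L$ be a 6-cycle. Then $W$ is the reflection group of a right-angled hyperbolic hexagon, with orbifold Euler characteristic $-1/2$.

Map $W$ onto $(\mathbb Z/2)^2$ by sending $S_1$ and $S_2$ to the two standard generators. This map is injective on point stabilizers, and its kernel preserves orientation. The kernel is therefore the fundamental group of the closed orientable surface of Euler characteristic $-2$.

Every closed orientable surface of genus at least two finitely covers this surface. Finite-index subgroups are quasiconvex, so Theorem A and Remark 5.1 apply. ∎

## 6. Proof of Theorem C

We apply Theorem A to a Coxeter group that is virtually free-by-cyclic, and then restrict the extension to the fibre. Kent and Leininger pointed out the analogous strategy for mapping class groups [KeL07, §8]. The Morse function below is an instance of the method of Jankiewicz–Norin–Wise [JNW].

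**Lemma 6.1.** *There is a finite bipartite graph $L$ without 4-cycles such that $W_L$ has an index-four subgroup $\Gamma=K\rtimes\mathbb Z$, with $K$ non-abelian free of finite rank.*

*Proof.* **The graph.** Let $S_1^+,S_1^-,S_2^+,S_2^-$ be four copies of $\mathbb Z/257$, and put $S_j=S_j^+\sqcup S_j^-$. Partition $\{1,2,4,\dots,128\}$ into four pairs $D_{\epsilon\delta}$, indexed by $\epsilon,\delta\in\{+,-\}$. For each $d\in D_{\epsilon\delta}$, join $i\in S_1^\epsilon$ to $i+d\in S_2^\delta$ by an edge labelled $d$.

Distinct edges at a vertex have distinct labels. The consecutive labels of a 4-cycle would satisfy $d_1+d_3\equiv d_2+d_4\pmod{257}$. Both sums lie between $2$ and $256$, so they would be equal. A sum of two powers of two determines its summands, so $d_1\in\{d_2,d_4\}$, a contradiction. Hence there are no 4-cycles.

Since $257$ is prime, each set $S_1^\epsilon\cup S_2^\delta$ spans a single cycle. Delete one edge from each of these four cycles, and call the result $L$. Each $S_1^\epsilon\cup S_2^\delta$ now spans a path.

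**The Morse function.** Let $X$ be the Davis complex of $W=W_L$. It is a contractible square complex with vertex set $W$ and vertex links $L$, and $W$ acts on it properly and cocompactly [Da].

Let $s\in S_j^\pm$ act on $\mathbb R^2$ by the reflection $z_j\mapsto\pm1-z_j$, fixing the other coordinate. This defines an action of $W$. Write the linear part of $g\in W$ as $\operatorname{diag}(\sigma_1(g),\sigma_2(g))$, and put
$$\Gamma=\ker(\sigma_1,\sigma_2).$$
This subgroup has index four. It acts freely on $X$, because each point stabilizer is conjugate into a subgroup generated by a vertex or an edge of $L$, and $(\sigma_1,\sigma_2)$ is injective on those subgroups.

The orbit map $g\mapsto g\cdot0$ extends to an equivariant map $X\to\mathbb R^2$ that sends each square isometrically to a unit square. Let $f\colon X\to\mathbb R$ be the sum of its coordinates. Then $f$ is affine on cells, takes integer values on vertices, and satisfies
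$$f(gs)-f(g)=\pm\sigma_j(g)\qquad(s\in S_j^\pm).$$
The ascending link at $g$ is therefore spanned by $S_1^{\sigma_1(g)}\cup S_2^{\sigma_2(g)}$. The descending link is spanned by the other two sets. Both links are paths.

By the Bestvina–Brady Morse lemma [BB, §2], enlarging an interval $J$ changes $f^{-1}(J)$, up to homotopy, by coning off ascending and descending links. These links are contractible, so the inclusion $f^{-1}(1/2)\hookrightarrow X$ is a homotopy equivalence. The level set is a graph, and is therefore a tree.

The group $\Gamma$ acts on $\mathbb R^2$ by translations. Thus $f$ is equivariant for an epimorphism $\Gamma\to2\mathbb Z$. Its kernel $K$ acts freely on the tree $f^{-1}(1/2)$. The quotient is compact, being a fibre of $X/\Gamma\to\mathbb R/2\mathbb Z$. Hence $K$ is free of finite rank and $\Gamma=K\rtimes\mathbb Z$.

Finally, $K$ is non-abelian, since $W$ contains $U(S_1)$ and so is not virtually solvable. ∎

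We use the following consequence of Paulin's theorem [Pa] and Rips theory [BF95]: *a torsion-free hyperbolic group with infinite outer automorphism group splits nontrivially, as an amalgam or HNN extension, over a trivial or infinite cyclic subgroup.*

*Proof of Theorem C.* Take $\Gamma=K\rtimes\langle z\rangle$ from Lemma 6.1, and $F$ from Theorem A. Put $G=F\rtimes K$. Then
$$E=F\rtimes\Gamma=G\rtimes\langle z\rangle$$
is torsion-free and hyperbolic.

No nonzero power of $z$ acts on $G$ by an inner automorphism. Otherwise $E$ would contain $G\times\mathbb Z$, and hence $\mathbb Z^2$. So $\operatorname{Out}(G)$ is infinite.

Suppose $G$ is hyperbolic. Then it splits nontrivially over a cyclic, possibly trivial, subgroup $Z$. Let $\mathcal T$ be the Bass–Serre tree, on which $G$ acts minimally.

If $F$ fixes a point of $\mathcal T$, then its fixed subtree is $G$-invariant because $F$ is normal. So $F$ fixes all of $\mathcal T$, and $F\le Z$. This is impossible, as $F$ is non-abelian.

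Hence the finitely generated group $F$ has a unique minimal invariant subtree, on which it acts with finitely many orbits of edges. By normality this subtree is $G$-invariant, so it equals $\mathcal T$. Therefore $F\backslash G/Z$ is finite. The cyclic image of $Z$ then has finite index in the non-abelian free group $G/F=K$, a contradiction. So $G$ is not hyperbolic.

It remains to check the three consequences. Realize the automorphisms given by a basis of $K$ as homotopy equivalences of a rose with fundamental group $F$. The union of their mapping tori along this rose is a finite aspherical 2-complex with fundamental group $G$. The mapping torus of a cellular homotopy equivalence realizing $z$ is a finite three-dimensional classifying space for $E$. Hyperbolic groups contain no Baumslag–Solitar subgroups, so neither does $G$. This proves (1) and (2). Statement (3) follows from Remark 5.1, applied to $K$. ∎
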